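\documentclass{article}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\rd}{\mathrm d}
\newcommand{\ri}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Airy}{\mathrm{Airy}_\beta}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Gibbs States of the Log-Gas for General $\beta$}
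\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine all infinite volume Gibbs states of the one-dimensional log-gas, for every $\beta>0$. Up to affine maps, the nonempty pure states are the Gaussian $\beta$-ensembles, the $\Airy$ process and the $\Sine$ process. We assume no stationarity, asymptotic density, rigidity or moment bound. The main step shows that the Gibbs property forces the Stieltjes transform to follow the square root of a polynomial of degree at most two. As a first application, we find all random Nevanlinna functions that solve the loop equations. This removes the restriction to rational $\beta$ in the characterization of $\Sine$ and $\Airy$ by Bourgade and Huang. As a second application, we prove edge universality with no hypothesis on an equilibrium measure: for potentials with uniformly bounded second derivative, the largest particle is asymptotically Tracy--Widom $\beta$ as soon as the top gaps are $o(N^{-1/2})$.
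\end{abstract}

\section{Introduction}

Wigner proposed that the fine structure of a complicated spectrum depends only on the symmetries of the operator. Dyson \cite{Dy} turned this into a question of statistical mechanics. He viewed the eigenvalues as a gas of charges on the line. For a general inverse temperature $\beta$ and potential $V$, its equilibrium density is
\begin{equation}\label{e:beta}
\frac1{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i=1}^Ne^{-\beta NV(\lambda_i)/2},
\end{equation}
and its Langevin dynamics is the $\beta$-Dyson Brownian motion. Dyson expected every small portion of the gas to settle quickly into a local equilibrium. Two such equilibria are familiar: the $\Sine$ process in the bulk \cite{VV}, and the $\Airy$ process at the edge \cite{RRV}.

Proofs of universality identify the local equilibrium from macroscopic information. In the work of Adhikari and Huang \cite{AH}, for example, the limiting density is assumed to vanish like a square root. This leads to rigidity of the particles, and rigidity permits a comparison with the Gaussian ensemble. Arguments of this kind show that a given model has a given limit. They leave open the question of which local equilibria exist at all.

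We answer this question. Particles $x_i$ act on a test charge through the field $\sum_i(x_i-z)^{-1}$. Every locally uniform limit of such finite sums has the form
\begin{equation}\label{e:field}
s(z)=b+cz+\sum_i\Big(\frac1{x_i-z}-\frac{x_i}{1+x_i^2}\Big),\qquad b\in\R,\quad c\ge0,\quad\sum_i\frac1{1+x_i^2}<\infty,
\end{equation}
where $b+cz$ records the charges that have escaped to infinity. A Gibbs state is a random field \eqref{e:field} whose particles in each bounded interval are in thermal equilibrium with the rest of the field. Theorem \ref{t:main} states that every Gibbs state is a mixture of empty states and of affine images of the following:
\begin{enumerate}
\item the Gaussian $\beta$-ensembles with finitely many particles;
\item the $\Airy$ process;
\item the $\Sine$ process.
\end{enumerate}
In particular, an infinite log-gas in equilibrium that has a largest particle is the $\Airy$ process, up to an independent shift and dilation. The square root behavior of its density is part of the conclusion.

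The reason is easiest to see at $\beta=\infty$. Write $s=-f'/f$. The forces on the particles balance exactly when $s^2-s'=f''/f$ has no poles. Liouville's theorem then makes this function a polynomial of degree at most two, which leads to Hermite, Airy and trigonometric functions $f$. At finite $\beta$ the analogous function $s^2+(2/\beta-1)s'$ has a double pole at every particle. However, the sum of its principal parts is a divergence with respect to the Gibbs state. The variance of this divergence is controlled by exactly the convergent series in \eqref{e:field}. We can therefore subtract all the poles, and what remains is again a polynomial of degree at most two. Rigidity follows from this. Uniqueness for a given polynomial then follows from monotonicity at the edge, and from convexity in the bulk.

We give two applications. Theorem \ref{t:loop} finds all solutions of the loop equations, for every real $\beta>0$. Here we do not even assume that the solution comes from a point process, since the equations force its measure to consist of unit atoms. Theorem \ref{t:edge} proves edge universality by compactness. It covers log-gases with arbitrary frozen charges to their left, and arbitrary symmetric Hamiltonians whose second derivatives are negligible on the scale of the top gaps. No local law is needed as an input.

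\subsection{Related Results in the Literature}

Universality for \eqref{e:beta} with general $\beta$ was proved in \cite{BEY1,Sh} in the bulk and in \cite{BEY2,KRV,BFG} at the edge, under regularity hypotheses on the potential and its equilibrium measure. Dyson Brownian motion at the edge was treated in \cite{LY,AH}. Our results concern equilibrium, and do not contain these dynamical theorems. Critical edges, where the density vanishes to higher order, have different limits \cite{CIK}. For those the series in \eqref{e:field} diverges, and a non-convex external potential is needed to hold the particles in place.

The Gibbs property of $\Sine$ was established by Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM}, who raised the question of uniqueness. For $\beta=2$ see \cite{Bu,KM}. Erbar, Huesmann and Lebl\'e \cite{EHL} proved that the free energy has a unique minimizer among stationary processes of unit intensity. The Airy and $\Airy$ line ensembles were characterized in \cite{AgH,HZ}, with the behavior at infinity prescribed.

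The closest work is that of Bourgade and Huang \cite{BH}. They proved, for rational $\beta$, that the bulk and edge loop equations characterize $\Sine$ and $\Airy$. Their argument passes through holonomic systems of differential equations, which we do not use.

Several of our tools are borrowed. Proposition \ref{p:moment} adapts the moment estimate of Bourgade, Mody and Pain \cite{BMP}; local laws for the limiting processes are also derived from loop equations in \cite{BH,BSZ}. Monotone comparison with a slightly displaced copy is used at the edge in \cite{AgH,HZ}. Convexity in the gap variables underlies \cite{BEY1,EHL}, and we exploit it through Maurey's argument \cite{Ma}. For short range interactions, the equivalence of the Gibbs property with integration by parts is proved in \cite{AKR}.

\section{Background}

In this section we define Gibbs states and loop equations, and collect the identities that relate them. We fix $\beta>0$ and write
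\[
\theta=\beta/2,\qquad\alpha=2/\beta-1,\qquad\eta=|\Im z|,\qquad\|X\|_q=(\E|X|^q)^{1/q}.
\]
Constants may depend on $\beta$. We also fix an even function $\chi\in C_c^\infty((-2,2))$ that equals $1$ on $[-1,1]$.

Let $\cN$ be the space of Nevanlinna functions
\begin{equation}\label{e:nev}
s(z)=b+cz+\int\Big(\frac1{x-z}-\frac x{1+x^2}\Big)\rd\nu(x),\qquad z\in\C\setminus\R,
\end{equation}
where $b\in\R$, $c\ge0$, and $\nu$ is a positive measure that integrates $(1+x^2)^{-1}$. We give $\cN$ the topology of locally uniform convergence. Then $\nu$ depends continuously on $s$ for the vague topology, and the sets $\{|s(w)|\le M\}$ are compact for each nonreal $w$. From \eqref{e:nev},
\begin{equation}\label{e:basic}
|s(z)|\le3|s(\ri)|\frac{1+|z|^2}\eta,\qquad|s'(z)|\le c+\int\frac{\rd\nu(x)}{|x-z|^2}=\frac{|\Im s(z)|}\eta.
\end{equation}
We call $s$ a \emph{configuration} if $\nu$ is a sum of unit masses at distinct points, its \emph{particles}. For a bounded open interval $I$, let
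\[
s_I(z)=s(z)-\int_I\frac{\rd\nu(x)}{x-z},\qquad\cF_I=\sigma\big(s_I,\nu(I)\big).
\]
The function $s_I$ is analytic across $I$, and is real and nondecreasing there. The $\sigma$-algebras $\cF_I$ decrease as $I$ grows. Their intersection is the tail $\sigma$-algebra.

By the \emph{gas of $n$ particles with potential $U$} on an interval we mean the probability density proportional to
\begin{equation}\label{e:gas}
\prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^ne^{-\beta U(x_i)}.
\end{equation}

\begin{definition}\label{d:gibbs}
A Gibbs state is a probability measure on configurations with the following property. For every bounded open interval $I$, given $\cF_I$, the particles in $I$ form the gas \eqref{e:gas} on $I$ with $n=\nu(I)$ and $U'=s_I$. A Gibbs state is pure if its tail $\sigma$-algebra is trivial.
\end{definition}

By the general theory of specifications \cite{Dyn}, the conditional laws of a Gibbs state given the tail are almost surely pure Gibbs states. Thus every Gibbs state is a mixture of pure ones. The affine maps
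\begin{equation}\label{e:affine}
s(z)\mapsto a\,s(az+t),\qquad a\in\R\setminus\{0\},\quad t\in\R,
\end{equation}
preserve Gibbs states and purity.

We will also resample blocks of consecutive particles. Let $x_1,x_2,\dots$ be either the particles to the right of $0$ in increasing order, or all the particles in decreasing order when there is a largest one. Put $s^{(K)}(z)=s(z)-\sum_{k\le K}(x_k-z)^{-1}$. Given $s^{(K)}$, the particles $x_1,\dots,x_K$ form the gas with $U'=s^{(K)}$ on $(0,x_{K+1})$, respectively on $(x_{K+1},\infty)$. To see this, apply Definition \ref{d:gibbs} with $I=(0,R)$, respectively $I=(-R,R)$, condition on the other particles in $I$, and let $R\to\infty$.

\begin{lemma}\label{l:mono}
Consider two gases of $n$ ordered particles, with one-particle weights $w,\hat w\ge0$ in place of $e^{-\beta U}$. If $\hat w(x)w(y)\ge\hat w(y)w(x)$ whenever $x\ge y$, then the second gas stochastically dominates the first.
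\end{lemma}
\begin{proof}
The function $(x-y)_+^\beta$ is a log-concave function of $x-y$, so it is log-supermodular. Hence the two densities satisfy $\hat\varrho(\mathbf x\vee\mathbf y)\varrho(\mathbf x\wedge\mathbf y)\ge\hat\varrho(\mathbf x)\varrho(\mathbf y)$. By the Holley--Preston inequality \cite{KR}, this condition implies stochastic domination.
\end{proof}

Next we describe the Gibbs property infinitesimally. A \emph{test function} is a function $F(s)=\Phi(s(w_1),\dots,s(w_k))$ with $k\ge1$, nonreal $w_j$, and $\Phi\in C_c^\infty(\C^k)$. Test functions have compact support in $\cN$, and they determine measures on $\cN$. Moving the mass of $\nu$ along a vector field $v\in C_c^\infty(\R)$ gives the derivative
\[
D_vs(w)=-\int\frac{v(x)}{(x-w)^2}\rd\nu(x).
\]
We extend $D_v$ to test functions by the chain rule, using $\overline{s(w)}=s(\bar w)$. On configurations, $D_v=\sum_iv(x_i)\partial_{x_i}$. For any $I\supset\operatorname{supp}v$, define
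\begin{equation}\label{e:A}
\cA_v=\theta\iint_{I^2}\frac{v(x)-v(y)}{x-y}\rd\nu(x)\rd\nu(y)+(1-\theta)\int v'\,\rd\nu-\beta\int v\,s_I\,\rd\nu.
\end{equation}

We can express $\cA_v$ through $s$. For $r>0$ let $\tilde v(x+\ri y)=\big(v(x)+\ri yv'(x)-\tfrac12y^2v''(x)\big)\chi(y/r)$, so that $\bar\partial\tilde v=O(y^2)$, and put
\[
[g,v]=-\frac1\pi\int_\C g(u)\,\bar\partial\tilde v(u)\,\rd^2u.
\]
If $h$ is holomorphic near the support of $\tilde v$, the Cauchy--Pompeiu formula gives $[h,v]=0$ and $[h(u)/(u-z),v]=h(z)\tilde v(z)$. Writing $s(u)=s_I(u)-\int_I(u-x)^{-1}\rd\nu(x)$, we obtain
\begin{equation}\label{e:pair}
[s,v]=-\int v\,\rd\nu,\qquad\cA_v=\theta\,[T,v],\qquad\text{where}\quad T=s^2+\alpha s'.
\end{equation}
In particular $\cA_v$ does not depend on $I$, and is continuous on $\cN$.

\begin{proposition}\label{p:ward}
A probability measure on $\cN$ is a Gibbs state if and only if
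\begin{equation}\label{e:ward}
\E[\cA_vF+D_vF]=0
\end{equation}
for all $v\in C_c^\infty(\R)$ and all test functions $F$.
\end{proposition}

The ``only if'' part is integration by parts in \eqref{e:gas}, whose density is absolutely continuous in each variable for every $\beta>0$. It applies to any $F$ that is smooth in the particle positions, provided $F$ and $D_vF$ are bounded and vanish outside a compact subset of $\cN$. We postpone the converse to Appendix \ref{a:ward}. Since \eqref{e:ward} passes to weak limits, every limit of finite gases on intervals increasing to $\R$, with arbitrary charges frozen outside, is a Gibbs state.

Finally, for nonreal $z$ let $v_z(x)=1/(z-x)$ and $D_z=D_{v_z}$. Explicitly,
\begin{equation}\label{e:Dz}
D_zs(w)=\int\frac{\rd\nu(x)}{(x-z)(x-w)^2}=\partial_w\frac{s(z)-s(w)}{z-w}.
\end{equation}

\begin{definition}
A random $s\in\cN$ solves the loop equations with a function $P$ if, for all nonreal $z$ and all test functions $F$,
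\begin{equation}\label{e:loop}
\E\Big[\big(s(z)^2+\alpha s'(z)-P(z)\big)F\Big]+\frac2\beta\,\E[D_zF]=0.
\end{equation}
\end{definition}

The usual hierarchy takes $F=s(w_1)\cdots s(w_k)$; the two forms are equivalent by Remark \ref{r:poly}. The map \eqref{e:affine} changes $P(z)$ into $a^2P(az+t)$. If $P$ is a deterministic entire function, pairing \eqref{e:loop} with $v$ gives \eqref{e:ward}, where \eqref{e:basic} justifies the use of Fubini's theorem.

\section{Square Root Behavior}

In this section we show that the Stieltjes transform of any pure state follows the square root of a polynomial. The following proposition is the main step of the paper.

\begin{proposition}\label{p:P}
Every Gibbs state solves the loop equations with a random real polynomial $P$ of degree at most two, which is tail measurable. In a pure state, $P$ is deterministic.
\end{proposition}

\begin{proof}
For $L\ge1$ let $\chi_L(x)=\chi(x/L)$, extended with $r=L$, so that $\tilde\chi_L=1$ on the square $[-L,L]^2$. For $|z|<L$ set
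\[
R_L(z)=\big[T(u)/(u-z),\chi_L\big].
\]
This function is holomorphic, and real on the real axis. For nonreal $z$ we have
\begin{equation}\label{e:RL}
\theta^{-1}\cA_{\chi_Lv_z}=[T,\chi_Lv_z]=T(z)-R_L(z).
\end{equation}
Indeed, $T$ is meromorphic with real poles of order two. The second equality holds when $T$ is replaced by a holomorphic function, since both sides vanish. It holds for $1/(u-x)$, since both sides equal $\chi_L(x)/(z-x)$, and hence also for $1/(u-x)^2$.

\emph{Step 1: convergence of $R_L$.} Let $v$ and $F$ be real. Differentiating \eqref{e:A}, and using $s_I'(x)=c+\int_{I^c}(x-y)^{-2}\rd\nu(y)$, we find $D_v\cA_v=\cA_{vv'}-\cH_v$, where
\[
\cH_v=\theta\iint_{\R^2}\Big(\frac{v(x)-v(y)}{x-y}\Big)^2\rd\nu(x)\rd\nu(y)+(1-\theta)\int(v')^2\rd\nu+\beta c\int v^2\rd\nu.
\]
Apply \eqref{e:ward} to the function $\cA_vF^2$ with the field $v$, and to $F^2$ with the field $vv'$. This gives
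\[
\E[\cA_v^2F^2]=\E[F^2\cH_v]+\E[D_{vv'}(F^2)]-2\E[\cA_vF\,D_vF],
\]
and therefore
\begin{equation}\label{e:var}
\E[\cA_v^2F^2]\le2\E[F^2\cH_v]+2\E[D_{vv'}(F^2)]+4\E[(D_vF)^2].
\end{equation}
Fix a nonreal $z$, and let $v$ be the real or imaginary part of $(\chi_{L'}-\chi_L)v_z$, with $L'>L$. Then $v=0$ on $[-L,L]$. Uniformly in $L$ and $L'$, we have $|v(x)|\le C(1+|x|)^{-1}$ and $|v'(x)|\le C(1+|x|)^{-2}$. Consequently
\[
\Big|\frac{v(x)-v(y)}{x-y}\Big|\le\frac C{(1+|x|)(1+|y|)}.
\]
To check this for $|x|\le|y|$, use the bound on $v$ if $|x-y|\ge(1+|y|)/2$, and the bound on $v'$ otherwise.

On the support of $F$, the quantity $\Im s(\ri)=c+\int(1+x^2)^{-1}\rd\nu$ is bounded. So the right side of \eqref{e:var} is at most
\[
C_{F,z}\,\E\Big[\mathbf 1_{\operatorname{supp}F}\int_{|x|\ge L}\frac{\rd\nu(x)}{1+x^2}\Big],
\]
which tends to zero by dominated convergence. By \eqref{e:RL}, $R_L(z)F$ converges in $L^2$ for every test function $F$. In particular, $R_L(z)$ converges in probability to a limit $P(z)$. Letting $L\to\infty$ in \eqref{e:ward} with $v=\chi_Lv_z$ gives \eqref{e:loop}.

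\emph{Step 2: the degree.} Fix $s$ and write $y=\Im u$. The support of $\bar\partial\tilde\chi_L$ has area $O(L^2)$ and lies in $\{L\le|u|\le3L\}$. On it we have $|\bar\partial\tilde\chi_L|\le Cy^2/L^3$, and $|T(u)|\le C_sL^4/y^2$ by \eqref{e:basic}. Hence $|R_L'''(z)|\le C_s/L$ for $|z|\le L/2$. Thus $R_L$ differs from its quadratic Taylor polynomial at $0$ by $o(1)$, locally uniformly. By Step 1 at three points, the coefficients of this polynomial converge in probability. So $P$ is a real polynomial of degree at most two.

\emph{Step 3: tail measurability.} Fix $I$ and $x_*\in I$. The function $s^I(u)=s_I(u)+\nu(I)/(x_*-u)$ is $\cF_I$-measurable. For large $|u|$,
\begin{equation}\label{e:sI}
|s(u)-s^I(u)|+|u|\,|s'(u)-(s^I)'(u)|\le C_I\,\nu(I)\,|u|^{-2}.
\end{equation}
Replacing $s$ by $s^I$ therefore changes $T$ by at most $C_{s,I}/|y|$ on the support of $\bar\partial\tilde\chi_L$, for large $L$. It changes $R_L(z)$ by at most $C_{s,I}/L$ for $|z|\le L/2$. Choose $L_j\to\infty$ such that $R_{L_j}$ converges almost surely, and define $P=\lim_jR_{L_j}$ where the limit exists and $P=0$ elsewhere. This functional takes the same value at $s$ and at $s^I$, for every $I$.
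\end{proof}

\begin{proposition}\label{p:moment}
Suppose that $s$ solves the loop equations with a deterministic $P$. Let $d(z)$ be the distance from $s(z)$ to the nearer of the two square roots of $P(z)$. Then for all integers $q\ge1$ and all nonreal $z$,
\[
\|d(z)\|_{2q}\le C\sqrt q/\eta,
\]
where $C$ depends only on $\beta$.
\end{proposition}

\begin{proof}
All functions are evaluated at $z$. Let $Q=s^2-P$ and $\phi=\phi(|Q|^2)$, where $\phi(t)=t^{q-1}(1+\eps t)^{-q}$ and $\eps>0$. Note that $|t\phi'(t)|\le q\phi(t)$. By \eqref{e:basic} and \eqref{e:Dz},
\[
|s'|\le|s|/\eta,\qquad|D_zs(z)|,\ |D_zs(\bar z)|\le|s|/\eta^2.
\]
The function $F=\bar Q\phi$ and its gradient in $s$ are $O((1+|s|)^{-2})$. So $F$ may be used in \eqref{e:loop}, by truncation and dominated convergence. We obtain
\[
\E[|Q|^2\phi]\le C\eta^{-1}\E[|s||Q|\phi]+Cq\eta^{-2}\E[|s|^2\phi].
\]
Using $|s|^2\le|Q|+|P|$ and Young's inequality, we get
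\[
\E[|Q|^2\phi]\le\tfrac12B^2\,\E[\phi],\qquad B=C\Big(\frac{\sqrt{q|P|}}\eta+\frac q{\eta^2}\Big).
\]
Since $B^2\phi\le|Q|^2\phi+B^{2q}$, it follows that $\E[|Q|^2\phi]\le B^{2q}$. Letting $\eps\to0$ gives $\|Q\|_{2q}\le B$.

The farther square root is at distance at least $\max(d,|P|^{1/2})$ from $s$. We conclude from $d\le|Q|^{1/2}$ if $|P|\le q/\eta^2$, and from $d\le|Q|/|P|^{1/2}$ otherwise.
\end{proof}

\begin{remark}\label{r:poly}
By Proposition \ref{p:moment}, $s(z)$ has all moments, so \eqref{e:loop} extends to $F=s(w_1)\cdots s(w_k)$ with $k\ge0$. Conversely, suppose that $s(\ri)$ has all moments and that \eqref{e:loop} holds for these products. The proof above then works with $\eps=0$ and gives Gaussian tails. Summing power series extends \eqref{e:loop} to $F=\exp(\ri\sum_j\Re(\xi_js(w_j)))$, and Fourier inversion extends it to test functions.
\end{remark}

If $z\in\C_+$ and $m$ is a square root of $P(z)$ with $\Im m\ge0$, then
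\begin{equation}\label{e:Im}
|\Im s(z)-\Im m|\le d(z).
\end{equation}
This is clear if $m$ is the nearer root. Otherwise $d(z)\ge\Im s(z)+\Im m$.

For $N\ge0$, $c>0$ and $t\in\R$, the \emph{Gaussian state} $\mathsf G(N,c,t)$ is the law of $c(z-t)+\sum_{i\le N}(x_i-z)^{-1}$, where the $x_i$ form the gas on $\R$ with $U(x)=c(x-t)^2/2$. It is a Gibbs state. For large $L$, $R_L$ is the polynomial part of the rational function $T$, so
\begin{equation}\label{e:PG}
P(z)=c^2(z-t)^2-c(2N-\alpha).
\end{equation}
The \emph{constant state} $s\equiv b\in\R$ has no particles, and $P=b^2$.

\begin{proposition}\label{p:tri}
A pure state with finitely many particles is constant or Gaussian. For a pure state with infinitely many particles, $P$ has degree one or is a negative constant.
\end{proposition}

\begin{proof}
The variables $N=\nu(\R)$ and $c$ are tail measurable, hence deterministic. If $N<\infty$, then $s(z)=b_0+cz+\sum_i(x_i-z)^{-1}$ with $b_0$ deterministic too. Conditionally on lying in $I$, the particles form the gas on $I$ with $U(x)=b_0x+cx^2/2$. Letting $I\uparrow\R$, we see that \eqref{e:gas} is integrable on $\R^N$ and gives their law. If $N\ge1$, this forces $c>0$.

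Let $N=\infty$. Then $\eta(\Im s(\ri\eta)-c\eta)=\int\eta^2(x^2+\eta^2)^{-1}\rd\nu\to\infty$. Let $m(\ri\eta)$ be a square root of $P(\ri\eta)$ with nonnegative imaginary part. Proposition \ref{p:moment} and \eqref{e:Im} give
\begin{equation}\label{e:inf}
\eta\,(\Im m(\ri\eta)-c\eta)\to\infty.
\end{equation}
Since $s(\ri\eta)/(\ri\eta)\to c$, the coefficient of $z^2$ in $P$ is $c^2$. If $c>0$, then $m(\ri\eta)=c(\ri\eta-t)+O(1/\eta)$ with $t$ real, contradicting \eqref{e:inf}. So $c=0$, and \eqref{e:inf} also excludes nonnegative constants.
\end{proof}

\section{Rigidity Estimates}

After an affine map, a pure state with infinitely many particles falls into one of two cases. In each, $m\in\cN$ denotes the square root of $P$, and $\rho$ is its measure:
\[
\begin{array}{llll}
\text{edge:}&P(z)=z,&m(z)=\sqrt z,&\rd\rho=\pi^{-1}\sqrt{(-x)_+}\,\rd x,\\[2pt]
\text{bulk:}&P(z)=-\pi^2,&m(z)=\ri\pi\ \text{ on }\C_+,&\rd\rho=\rd x.
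\end{array}
\]
The classical locations at the edge are $\gamma_k=-(3\pi k/2)^{2/3}$.

\begin{proposition}\label{p:rigid}
In both cases, for every $q\ge1$ and all nonreal $z$,
\begin{equation}\label{e:local}
\|s(z)-m(z)\|_q+\eta\|s'(z)-m'(z)\|_q\le C_q/\eta.
\end{equation}
Almost surely, for $J=[0,R]$ and for $J=[-R,0]$,
\begin{equation}\label{e:count}
\nu(J)-\rho(J)=O(R^{1/10})\qquad\text{as }R\to\infty.
\end{equation}
In the edge case, almost surely, the particles can be listed as $x_1>x_2>\cdots$, and $x_k-\gamma_k\to0$.
\end{proposition}

\begin{proof}
By Proposition \ref{p:moment} and \eqref{e:Im}, $\|\Im(s-m)(z)\|_q\le C_q/\eta$. For a holomorphic function $g$ we have
\[
g'(z)=\frac{\ri}{\pi r}\int_0^{2\pi}\Im g(z+re^{\ri t})\,e^{-\ri t}\,\rd t.
\]
With $r=\eta/2$, this gives the bound on $s'-m'$. On the positive imaginary axis $|m|\le\sqrt2\Im m$, and so $|s-m|\le4d$ there, whichever root is nearer. Integrate $s'-m'$ from $\ri H$ to $\Re z+\ri H$ and then down to $z\in\C_+$. Letting $H\to\infty$ proves \eqref{e:local}.

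Call $v$ a bump of width $r$ if it is supported in an interval of length $r$ and $|v^{(k)}|\le Cr^{-k}$ for $k\le3$. Then $|\bar\partial\tilde v|\le Cy^2/r^3$, and $\tilde v$ is supported in a rectangle with sides $O(r)$. By \eqref{e:pair} and \eqref{e:local}, $\|\int v\,\rd(\nu-\rho)\|_q\le C_q$.

For $R\ge2$, the indicator of $J$ lies between two functions that differ only within distance $1/R$ of its endpoints, each of which is a sum of $O(\log R)$ bumps of dyadic widths. Therefore $\|\nu(J)-\rho(J)\|_q\le C_q\log R$. The Borel--Cantelli lemma along $R=\sqrt n$, together with monotonicity in $R$, gives \eqref{e:count}.

In the edge case, \eqref{e:loop} with $F=1$ reads
\[
2m\,\E[s-m]+\alpha m'=-\E[(s-m)^2]-\alpha\E[s'-m'].
\]
Hence $\E[s(z)]-m(z)+\alpha/(4z)=O(|z|^{-1/2}\eta^{-2})$. Pair this with a nonnegative bump that equals $1$ on $[R,2R]$ and is supported in $[R/2,3R]$. The functions $m$ and $1/z$ are holomorphic in the right half plane, so they do not contribute. We get $\E[\nu([R,2R])]=O(R^{-3/2})$. Summing over dyadic $R$ shows that only finitely many particles are positive. Now \eqref{e:count} gives $k=\frac2{3\pi}|x_k|^{3/2}+O(|x_k|^{1/10})$, whence $x_k-\gamma_k\to0$.
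\end{proof}

Another consequence of \eqref{e:local} is that, for each fixed real $t$,
\begin{equation}\label{e:norm}
(s-m)(t+\ri2^j)\to0\quad\text{almost surely as }j\to\infty.
\end{equation}
Two elements of $\cN$ with the same measure differ by an affine function. So in each of the two cases, $s$ is a fixed function of its particles.

\section{Classification of Gibbs States}

We can now state our main results.

\begin{theorem}\label{t:main}
Let $\beta>0$. As $N\to\infty$, the states $\mathsf G(N,N^{-1/3}/2,-2N^{2/3})$ and $\mathsf G(N,\pi^2/(2N),0)$ converge weakly on $\cN$. Call their limits the Airy state and the Sine state. The pure Gibbs states are exactly the constant states, the Gaussian states, and the images of the Airy and Sine states under the maps \eqref{e:affine}. Every Gibbs state is a mixture of these.
\end{theorem}

These two sequences are the standard edge and bulk scalings of the Gaussian $\beta$-ensemble. So the particles $\fa_1>\fa_2>\cdots$ of the Airy state form the $\Airy$ process of \cite{RRV}, and $\fa_1$ has the Tracy--Widom $\beta$ law. The particles of the Sine state form the $\Sine$ process of \cite{VV}, scaled to unit intensity.

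\begin{theorem}\label{t:loop}
Let $\beta>0$ and let $P$ be an entire function. The loop equations with $P$ have a solution in $\cN$ if and only if $P$ is a real polynomial of degree at most one, or has the form \eqref{e:PG}. If $P$ is a nonnegative constant, then $s\equiv\pm\sqrt P$. In all other cases the solution is unique in law. It is a Gaussian state if $P$ has degree two, an affine image of the Airy state if $P$ has degree one, and a dilation of the Sine state if $P$ is a negative constant.
\end{theorem}

It remains to show that the polynomial determines the pure state.

\subsection{Uniqueness at the Edge}

\begin{proposition}\label{p:uedge}
There is at most one pure state with $P(z)=z$.
\end{proposition}

\begin{proof}
Let $s$ and $\tilde s$ be independent samples of two such states, and fix $\delta>0$. The function $\hat s(z)=\tilde s(z-\delta)$ is a sample of a Gibbs state, with particles $\hat x_k=\tilde x_k+\delta$. By Proposition \ref{p:rigid}, $\hat x_k-x_k\to\delta$. We claim that
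\begin{equation}\label{e:diff}
s(z)-\hat s(z)=\sum_{k\ge1}\Big(\frac1{x_k-z}-\frac1{\hat x_k-z}\Big).
\end{equation}
The series converges absolutely, and the two sides differ by an affine function. Both sides tend to zero along $z=\ri2^j$, the left by \eqref{e:norm} and the right by dominated convergence. This proves \eqref{e:diff}.

Let $\Omega_K$ be the event that $x_k\le\hat x_k$ for all $k>K$. It is determined by $s^{(K)}$ and $\hat s^{(K)}$, and $\bP(\Omega_K)\to1$. On $\Omega_K$, for $x>\hat x_{K+1}$,
\[
s^{(K)}(x)-\hat s^{(K)}(x)=\sum_{k>K}\Big(\frac1{x-\hat x_k}-\frac1{x-x_k}\Big)\ge0.
\]
Thus Lemma \ref{l:mono} applies to the conditional laws of the top $K$ particles. For a bounded continuous increasing function $G$ of finitely many coordinates, and large $K$, we get
\[
\E[G(x_1,x_2,\dots)]\le\E[G(\tilde x_1+\delta,\tilde x_2+\delta,\dots)]+2\|G\|_\infty\bP(\Omega_K^c).
\]
Let $K\to\infty$ and then $\delta\to0$. By symmetry, the two sequences of particles have the same law, and hence so do $s$ and $\tilde s$.
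\end{proof}

\subsection{Uniqueness in the Bulk}

In the bulk the fluctuations of distant particles do not decay, so we argue differently.

\begin{lemma}\label{l:stat}
A pure state with $P=-\pi^2$ is translation invariant.
\end{lemma}

\begin{proof}
Let $z=\ri\eta$ with $\eta\to\infty$. Since $c=0$, \eqref{e:Dz} shows that $zD_zs(w)\to-s'(w)$, boundedly on compact subsets of $\cN$. So for a test function $F$, \eqref{e:loop} gives
\begin{equation}\label{e:trans}
\frac{\rd}{\rd t}\Big|_{t=0}\E[F(s(\cdot+t))]=\theta\lim_{\eta\to\infty}\E[Y_\eta F],\qquad Y_\eta=z\,(T(z)+\pi^2).
\end{equation}
The variables $Y_\eta$ have mean zero, and they are bounded in $L^2$ by \eqref{e:local}. By \eqref{e:sI}, replacing $s$ by $s^I$ changes $Y_\eta$ by $o(1)$ in $L^2$. Therefore, for every $I$,
\[
\limsup_{\eta\to\infty}|\E[Y_\eta F]|=\limsup_{\eta\to\infty}\big|\E\big[Y_\eta\,\E[F|\cF_I]\big]\big|\le C\big\|\E[F|\cF_I]-\E[F]\big\|_2.
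\]
The right side tends to zero as $I\uparrow\R$, because the state is pure. So \eqref{e:trans} vanishes. Translates of test functions are test functions, and the lemma follows.
\end{proof}

\begin{proposition}\label{p:ubulk}
There is at most one pure state with $P=-\pi^2$.
\end{proposition}

\begin{proof}
Suppose that there are two, and mark the objects of the second with a tilde. Their particles form distinct stationary point processes, of intensity one by Proposition \ref{p:rigid}. Label the particles so that $\cdots<x_0\le0<x_1<\cdots$, and let $g_k=x_{k+1}-x_k$.

\emph{Step 1: a statistic that separates the states.} We use three facts from Palm theory \cite[Chapter 13]{DV}. The sequence $(g_k)$ is stationary under the Palm measure. Its Palm law determines the point process. Its original law has density $g_0>0$ with respect to its Palm law. In particular, the variables $\log g_K$ are tight.

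There is thus a bounded Lipschitz function $G:\R^p\to\R$ such that $G(\log g_1,\dots,\log g_p)$ has different Palm means $\Gamma\ne\tilde\Gamma$ in the two states. For $0<u_1<\dots<u_K<1$, put $\ell_k(u)=\log(K(u_{k+1}-u_k))$ and
\[
\Gamma_K(u)=\frac1K\sum_{k=1}^{K-p}G(\ell_k(u),\dots,\ell_{k+p-1}(u)).
\]
Take $u_i=x_i/L$ with $L=x_{K+1}$, and note that $L/K\to1$. By the ergodic theorem, $\Gamma_K(u)$ converges almost surely. The limit is tail measurable, so it equals $\Gamma$ in the first state and $\tilde\Gamma$ in the second.

\emph{Step 2: comparison of the conditional laws.} By \eqref{e:count} and integration by parts, the limit $\lim_R\sum_{|x_k|\le R}(x_k-z)^{-1}$ exists, and tends to $\ri\pi$ as $z\to\ri\infty$. By \eqref{e:norm} it equals $s(z)$. Integrating by parts in the same way over $\R\setminus(0,L)$, we find that almost surely, uniformly for $0<x<L$,
\[
s^{(K)}(x)=\log\frac x{L-x}+O\Big(\frac{K^{1/10}}x+\frac{K^{1/10}}{L-x}\Big).
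\]
Given $s^{(K)}$, the law $\mu_K$ of $u$ is the gas on $(0,1)$ with the convex potential $U$ given by $U'(t)=Ls^{(K)}(Lt)$. Let $M=K^{1/5}$. Since $L=K+O(K^{1/10})$, almost surely for large $K$ we have
\begin{equation}\label{e:U}
\Big|U'(t)-K\log\frac t{1-t}\Big|\le\frac M{t(1-t)},\qquad0<t<1.
\end{equation}
Let $\bar u_i=i/(K+1)$. Let $\Omega$ be the set of $u$ with $u_1\ge K^{-2}$, $1-u_K\ge K^{-2}$, and $|u_i-\bar u_i|\le M/K$ for all $i$. In both states $\bP(u\in\Omega)\to1$. With $\delta=|\Gamma-\tilde\Gamma|/3$, set
\[
A=\Omega\cap\{|\Gamma_K-\Gamma|\le\delta\},\qquad\tilde A=\Omega\cap\{|\Gamma_K-\tilde\Gamma|\le\delta\}.
\]
For each large $K$ we can fix realizations of $s^{(K)}$ and $\tilde s^{(K)}$ such that $\mu_K(A)\ge1/2$, $\tilde\mu_K(\tilde A)\ge1/2$, and \eqref{e:U} holds for both $U$ and $\tilde U$. For $u\in\Omega$,
\[
\sum_i\big|(U-\tilde U)(u_i)-(U-\tilde U)(\bar u_i)\big|\le2M\sum_i\Big|\int_{\bar u_i}^{u_i}\frac{\rd t}{t(1-t)}\Big|\le CM^2\log K.
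\]
Indeed, with $i_*=\min(i,K+1-i)$, the integral is $O(\log K)$ if $i_*\le4M$, and $O(M/i_*)$ otherwise. So $\rd\mu_K/\rd\tilde\mu_K$ varies by a factor $e^{o(K)}$ on $\Omega$. Its supremum there is at least $\mu_K(\Omega)\ge1/2$. We conclude that
\begin{equation}\label{e:lower}
\mu_K(A)\,\mu_K(\tilde A)\ge e^{-o(K)}.
\end{equation}

\emph{Step 3: convexity.} Let $u\in A$, $u'\in\tilde A$ and $t_k=\ell_k(u)-\ell_k(u')$. Then $\delta\le CK^{-1}\sum_k\min(1,|t_k|)$. By the Cauchy--Schwarz inequality, $\sum_k\log\cosh(t_k/2)\ge\kappa K$ for a constant $\kappa>0$.

Every factor in the density $\varrho$ of $\mu_K$ is log-concave on ordered vectors. Keeping the exact gain from the nearest neighbor factors, we get
\[
\varrho\Big(\frac{u+u'}2\Big)\ge\sqrt{\varrho(u)\varrho(u')}\prod_{k<K}\cosh(t_k/2)^\beta\ge e^{\beta\kappa K}\sqrt{\varrho(u)\varrho(u')}.
\]
The Pr\'ekopa--Leindler inequality gives $1\ge e^{\beta\kappa K}(\mu_K(A)\mu_K(\tilde A))^{1/2}$, contradicting \eqref{e:lower}.
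\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:loop}}

By Propositions \ref{p:tri}, \ref{p:uedge} and \ref{p:ubulk}, and by \eqref{e:PG}, the polynomial of a pure state is one of those listed in Theorem \ref{t:loop}. It determines the state, except for the sign of a constant state.

Suppose that $s$ solves the loop equations with an entire function $P$. Then \eqref{e:ward} holds, so the law of $s$ is a Gibbs state by Proposition \ref{p:ward}. Let $\hat P$ be its random polynomial from Proposition \ref{p:P}. Subtracting the two loop equations gives $\E[(\hat P(z)-P(z))F]=0$ for all test functions $F$. Hence $\hat P=P$ almost surely. Since $\hat P$ is an almost sure limit of functionals $R_{L_j}$, almost every pure component has polynomial $P$. Unless $P$ is a positive constant, these components all coincide, so the law of $s$ is pure and is determined by $P$. In particular, the Gaussian states are pure.

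It remains to construct solutions for $P(z)=z$ and $P=-\pi^2$. By \eqref{e:PG}, the polynomials of the two sequences in Theorem \ref{t:main} converge to $z$ and to $-\pi^2$. By Proposition \ref{p:moment}, both sequences are tight on $\cN$. The integrands in \eqref{e:loop} are continuous with compact support, so every limit point solves the limiting loop equations. Uniqueness shows that both sequences converge, and that their limits are pure. The maps \eqref{e:affine} supply the remaining polynomials of degree one and the remaining negative constants. \qed

\section{Edge Universality}

In this section we apply the classification to finite systems.

\begin{theorem}\label{t:edge}
Let $\beta>0$, and let $\lambda_1>\dots>\lambda_N$ have a probability density proportional to $\prod_{i<j}(\lambda_i-\lambda_j)^\beta e^{-\beta W_N(\lambda)}$. Assume one of the following.
\begin{enumerate}
\item[(a)] The particles are confined to $(0,\infty)$, and $W_N=\sum_iU_N(\lambda_i)$, where $U_N'$ is any element of $\cN$ whose measure is supported in $(-\infty,0]$.
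\item[(b)] The function $W_N\in C^2(\R^N)$ is symmetric, $|\partial_i\partial_jW_N|\le\Lambda_N$ for all $i,j$, and $\Lambda_N^{1/2}(\lambda_1-\lambda_k)\to0$ in probability for every fixed $k$.
\end{enumerate}
Then, as $N\to\infty$, in the sense of finite dimensional distributions,
\begin{equation}\label{e:ratio}
\Big(\frac{\lambda_1-\lambda_k}{\lambda_1-\lambda_2}\Big)_{k\ge1}\to\Big(\frac{\fa_1-\fa_k}{\fa_1-\fa_2}\Big)_{k\ge1}.
\end{equation}
If $W_N$ is a sum of one-particle terms, there are deterministic $E_N\in\R$ and $a_N>0$ such that $((\lambda_k-E_N)/a_N)_{k\ge1}\to(\fa_k)_{k\ge1}$.
\end{theorem}

Since (a) allows any sequence $U_N$, the convergence is uniform over all boundary conditions of this form. For \eqref{e:beta} with $V=V_N$ and $|V_N''|\le C$, hypothesis (b) says only that $\lambda_1-\lambda_k=o(N^{-1/2})$ in probability. The same is true after adding mean field interactions with bounded second derivatives. Some condition on the gaps is necessary, as the critical edges of \cite{CIK} show.

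We start with a comparison that controls the location of the edge.

\begin{lemma}\label{l:bk}
Suppose that $W_N$ is a sum of one-particle terms, and let $j+k\le N$. There is a coupling of $\lambda$ with a copy $\lambda'$ such that $\lambda'$ is independent of $(\lambda_1,\dots,\lambda_j)$ and $\lambda_{j+k}\le\lambda_k'$.
\end{lemma}

\begin{proof}
Given the top $j$ particles, the others form a gas of $N-j$ particles whose weight is multiplied by the nonincreasing function $\prod_{i\le j}(\lambda_i-x)_+^\beta$. Given the bottom $j$ particles, the others form a gas whose weight is multiplied by a nondecreasing function. By Lemma \ref{l:mono}, the second gas dominates the first, whatever the values of the conditioned particles. So the conditional law of $\lambda_{j+k}$ given $(\lambda_1,\dots,\lambda_j)$ is dominated by the law of $\lambda_k$. The quantile coupling gives the claim.
\end{proof}

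\subsection{Arbitrary Boundary Conditions}

\begin{proof}[Proof of \eqref{e:ratio} under (a)]
The density is log-concave, so all moments are finite. Let $x_k$ be the image of $\lambda_k$ under the deterministic increasing affine map for which $\E[x_1]=0$ and $\E[g_1]=1$, where now $g_k=x_k-x_{k+1}$. In these coordinates let $s(z)=U_N'(z)+\sum_k(x_k-z)^{-1}\in\cN$. We show that $s$ and each $x_k$ are tight.

The function $t\mapsto\bP(g_1>t)$ is log-concave, so $\bP(g_1>nt)\le\bP(g_1>t)^n$. Summing over $n\ge0$ gives $\bP(g_1\le t)\le t$. Thus $g_1$ and $1/g_1$ are tight. Lemma \ref{l:bk} with $j=k=1$ gives $g_1\ge(x_1-x_1')_+$ for an independent copy $x_1'$ of $x_1$. Hence $\E|x_1|\le\E|x_1-x_1'|\le2$.

For $k\le N-2$, integrate by parts with the vector field $g_k(\partial_k-\partial_{k+1})$. Each line in this direction meets the set of ordered vectors in a bounded segment, and the density vanishes at both ends. We obtain
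\begin{equation}\label{e:virial}
\E\Big[g_k^2\Big(c+\int_{\R\setminus\{x_k,x_{k+1}\}}\frac{\rd\nu(y)}{(y-x_k)(y-x_{k+1})}\Big)\Big]=2+\frac2\beta,
\end{equation}
where the integrand is nonnegative. For $k\ge2$, the atom $y=x_{k-1}$ contributes $g_k^2/(g_{k-1}(g_{k-1}+g_k))$. So $g_k/g_{k-1}$ is tight, and by induction each $x_k$ is tight.

For $k=1$ we use $(y-x_1)(y-x_2)\le(y-x_1)^2\le(1+x_1^2)(1+y^2)$. Then \eqref{e:virial} shows that $\Im s(\ri)$ is tight. In particular, the number of particles in any bounded interval is tight. As $N\to\infty$, the left wall of the gas must therefore tend to $-\infty$.

It remains to bound $b=\Re s(\ri)$. Consider the event that $|x_1|$, $1/g_1$ and $\Im s(\ri)$ are at most $M$. On it, \eqref{e:nev} gives $s^{(1)}(x)=b+O_M(1)$ for $|x-x_1|\le1/(2M)$. If also $\pm b\ge B$, then moving $x_1$ by $\mp1/(2M)$ multiplies the density by at least $C_M^{-1}e^{\beta B/(2M)}$. So the part of this event where $|b|\ge B$ has probability at most $2C_Me^{-\beta B/(2M)}$. This proves that $s$ is tight.

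Take a joint subsequential limit of $s$ and $(x_k)$. For fixed $v$, identity \eqref{e:ward} holds once the wall has passed the support of $v$. So the limit is a Gibbs state, by Proposition \ref{p:ward}. By vague convergence, its particles are the limits of the $x_k$. There are infinitely many, and there is a largest one. By Theorem \ref{t:main}, they are a mixture of increasing affine images of $(\fa_k)$. The ratios in \eqref{e:ratio} are invariant under these maps.
\end{proof}

\subsection{General Hamiltonians}

\begin{proof}[Proof of \eqref{e:ratio} under (b)]
Let $K=K_N\to\infty$ and $H=K^{-2}\Lambda_N^{-1/2}$. If $K$ grows slowly enough, then $\bP(\lambda_1-\lambda_{K+1}>H)\to0$. Condition on $\lambda_{K+1},\dots,\lambda_N$. Outside a set of vanishing probability, the conditional probability of $\lambda_1-\lambda_{K+1}>H$ is uniformly $o(1)$.

Expand $W_N$ in its first $K$ variables around the point where they all equal $\lambda_{K+1}$. By symmetry, the $K$ first derivatives there have a common value $b$. On the cube $[\lambda_{K+1},\lambda_{K+1}+2H]^K$ we get
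\[
W_N=\mathrm{const}+b\sum_{i\le K}\lambda_i+O(K^{-2}).
\]
On this cube, the conditional density is therefore proportional, up to a factor $1+o(1)$, to \eqref{e:gas} with
\[
U'(x)=b+\sum_{i>K}\frac1{\lambda_i-x}.
\]
Consider this unnormalized gas on all of $(\lambda_{K+1},\infty)$, and let $q_n$ be the mass that it gives to $\{nH<\lambda_1-\lambda_{K+1}\le(n+1)H\}$. Then $q_1=o(q_0)$. The sequence $(q_n)$ is log-concave by Pr\'ekopa's theorem, so $\sum_{n\ge1}q_n=o(q_0)$. Thus the gas is normalizable, and its total variation distance from the conditional law is $o(1)$. After a translation it satisfies (a) with $K$ particles. The uniform convergence in case (a) proves \eqref{e:ratio}.
\end{proof}

\begin{proof}[Proof of the last assertion of Theorem \ref{t:edge}]
By \eqref{e:ratio} and the Skorokhod representation, on an enlarged probability space there are random $E_N$ and $a_N>0$ with $((\lambda_k-E_N)/a_N)_k\to(\fa_k)_k$. We show that they can be replaced by their medians. Recall that $\fa_k-\gamma_k\to0$, and that $\gamma_{j+k}-\gamma_k\to0$ as $k\to\infty$. Fix a small $\eps>0$. Below we take $j$ large, then $k$ large, then $N$ large, and each estimate holds with probability $1-O(\eps)$.

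Put $\hat a=(\lambda_1-\lambda_j)/|\gamma_j|$. The three ratios
\[
\frac{a_N}{\hat a},\qquad\frac{\lambda_1-\lambda_k}{|\gamma_k|\hat a},\qquad\frac{\lambda_1-\lambda_{j+k}}{|\gamma_k|\hat a}
\]
are within $\eps$ of $1$. In the coupling of Lemma \ref{l:bk}, with $\hat a'$ defined from $\lambda'$, it follows that
\begin{equation}\label{e:scale}
\lambda_1-\lambda_1'\le|\gamma_k|\big((1+\eps)\hat a-(1-\eps)\hat a'\big).
\end{equation}
This inequality involves only the top $j$ particles of $\lambda$ and $\lambda'$, which are independent and identically distributed. So it also holds with their roles exchanged, and gives $\lambda_1'-\lambda_1\le2|\gamma_k|\hat a'$. Add this to \eqref{e:scale}, taken at an index $k'$ with $|\gamma_k|\le\eps|\gamma_{k'}|$. We obtain $\hat a'\le(1+C\eps)\hat a$. By independence, $\hat a$ is within a factor $1+C\eps$ of its median. Since $\eps$ is arbitrary, $a_N$ may be replaced by its median.

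Now rescale so that $a_N=1$. Then $\lambda_j-\gamma_j$, $\lambda_k-\gamma_k$ and $\lambda_{j+k}-\gamma_k$ are all within $\eps$ of $E_N$. The inequality $\lambda_{j+k}\le\lambda_k'$ gives $\lambda_j\le\lambda_j'+4\eps$. By independence, $\lambda_j$ is within $4\eps$ of its median. Hence $E_N$ may be replaced by its median.
\end{proof}

\appendix
\section{Proof of Proposition \ref{p:ward}}\label{a:ward}

Assume that a probability measure on $\cN$ satisfies \eqref{e:ward}. At this point $\nu$ is an arbitrary random measure.

\emph{Step 1: conditioning.} Fix $I$ and $v\in C_c^\infty(I)$. For $\varphi\in C_c^\infty(\R)$, Riemann sums for \eqref{e:pair} approximate $\int\varphi\,\rd\nu$ by linear combinations of values of $s$. They converge boundedly on compact subsets of $\cN$, together with their images under $D_v$. So \eqref{e:ward} holds for smooth functions of finitely many variables $s(w_j)$ and $\int\varphi_j\,\rd\nu$, provided $s(\ri)$ is bounded on their support. Here $D_v\int\varphi\,\rd\nu=\int v\varphi'\,\rd\nu$. Approximating $\mathbf 1_I$ by cutoffs that equal $1$ near $\operatorname{supp}v$, we may also use the variables $\int_I\varphi\,\rd\nu$ with $\varphi$ smooth and bounded on $I$.

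The variables $\nu(I)$ and $s_I(w)$ are thus allowed, and $D_v$ annihilates them. Multiplying by smooth compactly supported functions of these variables, we obtain almost surely
\begin{equation}\label{e:cond}
\E[\cA_v\Phi+D_v\Phi\mid\cF_I]=0,
\end{equation}
where $\Phi$ is any smooth function of finitely many integrals $\int_I\varphi_j\,\rd\nu$. By separability and bounded convergence, one exceptional set serves for all $v$ and $\Phi$.

\emph{Step 2: removing the potential.} By Fubini's theorem, there is a countable dense set of points $t$ for which $\log|x-t|$ is almost surely locally $\nu$-integrable. Call $I$ good if its endpoints belong to this set. For a good interval, a primitive $U$ of $s_I$ is almost surely bounded on $I$. Reweight the conditional law by $\exp(\beta\int_IU\,\rd\nu)$, and let $\E'$ be the new expectation. By \eqref{e:cond},
\begin{equation}\label{e:free}
\E'[\cA_v^0\Phi+D_v\Phi]=0,
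\end{equation}
where $\cA_v^0$ is \eqref{e:A} without its last term. By bounded convergence, \eqref{e:free} extends to polynomials $v$ that vanish at the endpoints of $I$.

\emph{Step 3: the measure consists of unit atoms.} Rescale so that $I=(-1,1)$, and suppose that the real number $n=\nu(I)$ is positive. Put
\[
\omega=\theta n+1-\theta,\qquad p_k=\int_Ix^k\rd\nu,\qquad\Delta=np_2-p_1^2=\frac12\iint_{I^2}(x-y)^2\rd\nu\,\rd\nu.
\]
Taking $(v,\Phi)=(1-x^2,p_1)$ and $(v,\Phi)=(x-x^3,1)$ in \eqref{e:free} gives
\[
2\omega\,\E'[p_1^2]=n-\E'[p_2],\qquad n\omega=(2\omega+1-\theta)\E'[p_2]+\theta\,\E'[p_1^2].
\]
Since $p_2<n$, the first equation shows that $\omega>0$. Elimination yields
\begin{align}
(2\omega+1)(2\omega-\theta)\,\E'[p_1^2]&=n(\omega+1-\theta),\label{e:q1}\\
(2\omega+1)(2\omega-\theta)\,\E'[\Delta]&=2n\omega(\theta n+1)(n-1).\label{e:q2}
\end{align}
If $\theta>1$, then $\omega>0$ gives $n>1-1/\theta$. If $\theta\le1$, then \eqref{e:q1} gives $2\omega>\theta$, and \eqref{e:q2} gives $n\ge1$. In either case, the mass of every good interval is zero or at least a fixed positive constant. So $\nu$ is almost surely a locally finite sum of atoms.

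We have $|D_v\Delta|\le2\|v'\|_\infty\Delta$. Hence $D_v\chi(\Delta/\eps)$ is bounded and tends to zero as $\eps\to0$. Replacing $\Phi$ by $\Phi\chi(\Delta/\eps)$, we see that \eqref{e:free} remains true after conditioning on $\{\Delta=0\}$, if this event has positive probability. In that case \eqref{e:q2} forces $n=1$. Every atom of $\nu$ is isolated by a good interval, so every atom has mass one.

\emph{Step 4: the conditional density.} Let $I$ be any bounded open interval. Given $\cF_I$, the particles in $I$ have a law $\mu$ on the open simplex $\{x_1<\dots<x_n\}\subset I^n$. The power sums $(p_1,\dots,p_n)$ map this simplex diffeomorphically onto an open set. So any smooth compactly supported function $\Phi$ on the simplex may be used in \eqref{e:cond}.

Let $\Phi$ be supported in $J_1\times\dots\times J_n$, where the $J_i$ are disjoint closed subintervals of $I$. Choose $v=1$ near $J_i$, and $v=0$ near the other $J_j$. Then \eqref{e:cond} becomes
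\[
\int(\partial_i\Phi+\Phi\,\partial_i\log\varrho)\,\rd\mu=0,
\]
where $\varrho$ is \eqref{e:gas} with $U'=s_I$. Thus the distribution $\mu/\varrho$ has zero gradient. The simplex is connected, so $\mu$ is proportional to $\varrho$. \qed

\begin{thebibliography}{99}
\small
\bibitem{AH} A. Adhikari and J. Huang. Dyson Brownian motion for general $\beta$ and potential at the edge. \emph{Probab. Theory Related Fields}, 178:893--950, 2020.
\bibitem{AgH} A. Aggarwal and J. Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.
\bibitem{AKR} S. Albeverio, Yu. Kondratiev and M. R\"ockner. Analysis and geometry on configuration spaces: the Gibbsian case. \emph{J. Funct. Anal.}, 157, 1998.
\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet. Transport maps for $\beta$-matrix models and universality. \emph{Comm. Math. Phys.}, 338, 2015.
\bibitem{BEY1} P. Bourgade, L. Erd\H os and H.-T. Yau. Universality of general $\beta$-ensembles. \emph{Duke Math. J.}, 163, 2014.
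\bibitem{BEY2} P. Bourgade, L. Erd\H os and H.-T. Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.}, 332:261--353, 2014.
\bibitem{BH} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.}, 390:1017--1079, 2022.
\bibitem{BSZ} P. Bourgade, M. Sodin and O. Zeitouni. The Paley--Wiener excess and a local law for the $\Sine$ process. arXiv:2611.12602.
\bibitem{Bu} A. I. Bufetov. Conditional measures of determinantal point processes. \emph{Funct. Anal. Appl.}, 54, 2020.
\bibitem{CIK} T. Claeys, A. Its and I. Krasovsky. Higher-order analogues of the Tracy--Widom distribution and the Painlev\'e II hierarchy. \emph{Comm. Pure Appl. Math.}, 63, 2010.
\bibitem{DV} D. J. Daley and D. Vere-Jones. \emph{An Introduction to the Theory of Point Processes}, Vol.~II. Springer, second edition, 2008.
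\bibitem{DHLM} D. Dereudre, A. Hardy, T. Lebl\'e and M. Ma\"ida. DLR equations and rigidity for the Sine-beta process. \emph{Comm. Pure Appl. Math.}, 74, 2021.
\bibitem{Dyn} E. B. Dynkin. Sufficient statistics and extreme points. \emph{Ann. Probab.}, 6, 1978.
\bibitem{Dy} F. J. Dyson. A Brownian-motion model for the eigenvalues of a random matrix. \emph{J. Math. Phys.}, 3:1191--1198, 1962.
\bibitem{EHL} M. Erbar, M. Huesmann and T. Lebl\'e. The one-dimensional log-gas free energy has a unique minimizer. \emph{Comm. Pure Appl. Math.}, 74, 2021.
\bibitem{HZ} J. Huang and L. Zhang. A convergence framework for $\Airy$ line ensemble via pole evolution. arXiv:2411.10586.
\bibitem{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.}, 10, 1980.
\bibitem{KRV} M. Krishnapur, B. Rider and B. Vir\'ag. Universality of the stochastic Airy operator. \emph{Comm. Pure Appl. Math.}, 69, 2016.
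\bibitem{KM} A. Kuijlaars and E. Mi\~na-D\'iaz. Universality for conditional measures of the sine point process. \emph{J. Approx. Theory}, 243, 2019.
\bibitem{LY} B. Landon and H.-T. Yau. Edge statistics of Dyson Brownian motion. arXiv:1712.03881.
\bibitem{Ma} B. Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.}, 1, 1991.
\bibitem{RRV} J. Ram\'irez, B. Rider and B. Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.}, 24, 2011.
\bibitem{Sh} M. Shcherbina. Change of variables as a method to study general $\beta$-models: bulk universality. \emph{J. Math. Phys.}, 55, 2014.
\bibitem{VV} B. Valk\'o and B. Vir\'ag. Continuum limits of random matrices and the Brownian carousel. \emph{Invent. Math.}, 177, 2009.
\end{thebibliography}

\end{document}
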